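\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Bigness is not a constructible condition]{Bigness of line bundles is not a constructible condition in characteristic zero}
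\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth projective family of complex rational fivefolds over a curve, and a line bundle that is big on a dense set of fibres although none of its positive multiples has a section on the very general fibre. We compute the volumes on these fibres: they decrease to zero.

We also give a family of log Calabi--Yau sixfolds whose anticanonical divisor is big on a dense set of fibres and has Iitaka dimension zero on the very general one. Finally we show that, for every $c\ge1$, nefness of a line bundle in codimension $c$ is not an open condition.
\end{abstract}

\maketitle
{\hypersetup{linkcolor=black}\tableofcontents}

\section*{Introduction}

The subject of this article is the variation of the positivity of a line bundle in a family of complex projective varieties.

Let $\mathcal{Y}\to T$ be a smooth projective family and let $L$ be a line bundle on $\mathcal{Y}$. For each $m$, the function $s\mapsto h^0(Y_s,mL_s)$ is constant on a dense open subset of $T$. This open set depends on $m$, so asymptotic properties of $L_s$ are a priori constant only outside a countable union of subvarieties. The \emph{constructibility problem} asks for which properties finitely many subvarieties are enough. They are enough for ampleness, which is an open condition \cite[Theorem 1.2.17]{Laz}. They are not enough for the Iitaka dimension: for the anticanonical divisor of the plane blown up at nine points, it jumps from $0$ to $1$ along the dense set of Halphen surfaces. Here we ask whether it can jump to its maximal value. In other words, if $L_s$ is \emph{big} for a Zariski dense set of points $s$, must $L$ be big on the generic fibre (Question \ref{question})?

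The answer is affirmative for the canonical bundle, by invariance of plurigenera \cite{Siu}. It is also affirmative when the volumes of the $L_s$ are bounded away from zero, by upper semicontinuity of the volume \cite{Jiao}. Negative answers are known in two other settings. In positive characteristic they come from the failure of openness of strong semistability, which underlies the examples of Brenner and Monsky \cite{BM} and of Langer \cite{Lan1,Lan2}. Over $\CC$, Lesieutre \cite{Les} found an $\RR$-divisor of square zero on the plane blown up at ten points that is nef for very general points, and fails to be nef along countably many hypersurfaces of the parameter space. There it is big. The first construction depends on the Frobenius morphism, and the second on the irrationality of the class. To our knowledge the case of line bundles in characteristic zero was open.

We show that the answer is negative in this case too. Theorem \ref{main} gives an explicit family of smooth rational fivefolds over a curve, with a line bundle $L$, such that on the very general fibre all the linear systems $|mL_s|$, $m\ge1$, are empty. On the other hand, for each solution in positive integers of the Pell equation $b^2-5a^2=1$, there are fibres on which
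$$
\vol(L_s)=\frac{100\,(b-a\sqrt5)^4\,(b+4a\sqrt5)}{a^3}>0 .
$$
Thus bigness is not constructible, and the positive volumes of a line bundle in a single family can accumulate at zero.

The case of the anticanonical bundle is of particular interest. Choi, Li and Zhou \cite[Question 1.1]{CLZ} ask whether a family with a Zariski dense set of fibres \emph{of Fano type} is generically of Fano type. This is known for surfaces, and when the anticanonical volumes of these fibres are constant. We refer to Lee and Nagaoka \cite{LN} for an account; they show that the analogous statement for Mori dream spaces is false. Since varieties of Fano type have big anticanonical divisor, it is natural to ask first whether this property passes to the generic fibre. Theorem \ref{anticanonical} shows that it does not, even for smooth rational varieties with a simple normal crossing anticanonical divisor.

A related and long-standing problem is whether \emph{nefness} of line bundles is an open condition in characteristic zero, see \cite[Section 1.4]{Laz} and \cite{Les}. We prove in Theorem \ref{codimension} that nefness in codimension $c$ is not open, for any $c\ge1$. We do not settle the problem for nefness itself, nor the question of Choi, Li and Zhou.

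The construction combines two known ideas. The first is Lesieutre's: $(-2)$-curves of growing degree, on special blow-ups of the plane, enlarge the effective cone near an irrational ray. The second is Cutkosky's \cite{Cut}: a split projective bundle encodes a segment of divisor classes in a single line bundle. The new point is the choice of the segment. We work on a product of two blown-up planes and couple their divisor classes by a linear map that reverses the sign of the intersection form. This gives a segment with integral endpoints that meets the pseudoeffective cone of the very general product in one irrational point. Each of the $(-2)$-curves opens this point up to an interval of big classes.

The article has two parts. Part \ref{part 1} deals with surfaces. Section \ref{notations} fixes the notation and introduces the family of blown-up planes. In Section \ref{surfaces} we compute the dimensions of the linear systems that we need, Theorem \ref{dimension}.

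Part \ref{part 2} contains the examples. In Section \ref{products} we pass to products of two surfaces, and in Section \ref{big section} we prove the main result, Theorem \ref{main}. Section \ref{anticanonical section} treats anticanonical divisors, and Section \ref{nef section} treats nefness in codimension $c$.

\part{Divisors on blown-up planes}\label{part 1}

\section{Notation and the constructibility problem}\label{notations}

We work over $\CC$. We use additive notation for line bundles when convenient, and $\PP(\mathcal{E})$ denotes the bundle of rank one quotients of $\mathcal{E}$.

\begin{notation}
The \emph{volume} of a line bundle $L$ on a smooth projective variety $Y$ of dimension $n$ is
$$
\vol(L):=\limsup_{m\to\infty}\frac{n!\,h^0(Y,mL)}{m^n},
$$
and $L$ is \emph{big} if $\vol(L)>0$. Equivalently, $|mL|$ defines a birational map for some $m\ge 1$, see \cite[Section 2.2]{Laz}.
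\end{notation}

\begin{question}\label{question}
Let $\mathcal{Y}\to T$ be a smooth projective morphism of complex varieties with connected fibres, and let $L$ be a line bundle on $\mathcal{Y}$. Assume that $L_s$ is big for all $s$ in a Zariski dense subset of $T$. Is $L_s$ big for very general $s$?
\end{question}

A dense constructible set contains a dense open set. Hence the answer would be affirmative if the set of points where $L_s$ is big were always constructible.

\subsection{A family of blow-ups at ten points}

\begin{notation}\label{family}
Let $\Gamma\subset\PP^2$ be a smooth cubic, with the group law whose origin is an inflection point. Fix points $p_2,\dots,p_{10}\in\Gamma$ that are linearly independent over $\ZZ$, and set
$$T:=\Gamma\setminus\{p_2,\dots,p_{10}\}.$$
For $s\in T$, let $X_s$ be the blow-up of $\PP^2$ at $p_1:=s,p_2,\dots,p_{10}$. These surfaces are the fibres of a smooth projective family $\mathcal{X}\to T$, the blow-up of $\PP^2\times T$ along ten disjoint sections.

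We identify all their Picard groups with the lattice $\Lambda$ spanned by the class $H$ of a line and the exceptional classes $E_1,\dots,E_{10}$. Each element of $\Lambda$ defines a line bundle on $\mathcal{X}$. The strict transform of $\Gamma$ is
$$
C=3H-\sum_{i=1}^{10}E_i=-K_{X_s},\qquad C^2=-1 .
$$
\end{notation}

\begin{notation}
Let $\Lambda_0\subset\Lambda$ be the orthogonal complement of $C$. It consists of the classes $D=dH-\sum m_iE_i$ with $3d=\sum m_i$. For $s\in\Gamma$ define a homomorphism
$$
\tau_s:\Lambda_0\to\Gamma,\qquad \tau_s(D):=m_1s+\sum_{i=2}^{10}m_ip_i .
$$
If $s\in T$, the degree zero line bundle $\OO_C(D)$ is trivial if and only if $\tau_s(D)=0$.
\end{notation}

\begin{notation}\label{plane}
We shall work in the sublattice of $\Lambda_0$ spanned by
$$
h:=10H-3\sum_{i=1}^{10}E_i,\qquad \beta:=E_1-E_2 .
$$
We have $h^2=10$, $\beta^2=-2$ and $h\cdot\beta=0$. The real classes $e_\pm:=h\pm\sqrt5\,\beta$ have square zero, and
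\begin{equation}\label{pairing}
(xh+y\beta)\cdot e_\pm=2\sqrt5\,(\sqrt5\,x\mp y).
\end{equation}
\end{notation}

\begin{notation}\label{pell}
For $k\ge1$ define positive integers $a_k,b_k$ and a positive real number $\epsilon_k$ by
$$
b_k+a_k\sqrt5=(9+4\sqrt5)^k,\qquad \epsilon_k:=b_k-a_k\sqrt5=(9+4\sqrt5)^{-k}.
$$
The pairs $(a_k,b_k)$ are the positive solutions of $b^2-5a^2=1$. The integers $a_k$ increase strictly, and
\begin{equation}\label{bounds}
2<\sqrt5<\frac{b_k}{a_k}\le\frac94<3,\qquad a_k\epsilon_k<1 .
\end{equation}
Set
$$
\alpha_k:=a_kh+b_k\beta,\qquad P_k:=b_kh+5a_k\beta .
$$
The Pell equation gives $\alpha_k^2=-2$, $P_k^2=10$, $P_k\cdot\alpha_k=0$ and
\begin{equation}\label{basis}
xh+y\beta=(b_kx-a_ky)\,P_k+(b_ky-5a_kx)\,\alpha_k .
\end{equation}
Finally, set
$$
T_k:=\{s\in\Gamma:\tau_s(\alpha_k)=0\},\qquad T_\infty:=\{s\in\Gamma:\tau_s\textrm{ is injective}\}.
$$
\end{notation}

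\begin{lemma}\label{parameters}
In the above notation, the following hold.
\begin{enumerate}
\item The complement of $T_\infty$ in $\Gamma$ is countable.
\item If $s\in T_k$, then $\ker\tau_s=\ZZ\alpha_k$.
\item The sets $T_\infty$ and $T_k$ are contained in $T$. Each $T_k$ is non-empty, and $\bigcup_{k\ge1}T_k$ is dense in $T$ in the classical topology.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $p_2,\dots,p_{10}$ are independent, a class in $\ker\tau_s$ with $m_1=0$ has $m_i=0$ for all $i$, and hence is zero. A class with $m_1\ne0$ lies in $\ker\tau_s$ for only finitely many $s$. This proves (1).

It also shows that $m_1$ embeds $\ker\tau_s$ in $\ZZ$. The class $\alpha_k$ is primitive in $\Lambda$, because its square is $-2$, and (2) follows.

If $s=p_i$ with $i\ge2$, then $E_1-E_i\in\ker\tau_s$. This class is not a multiple of any $\alpha_k$, so $s$ lies neither in $T_\infty$ nor in any $T_k$. The first multiplicity of $\alpha_k$ is $N_k:=3a_k-b_k$, and $N_k\ge\frac34a_k$ by \eqref{bounds}. Thus $T_k$ is a coset of the $N_k$-torsion subgroup of $\Gamma$, with $N_k\to\infty$. This proves (3).
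\end{proof}

\section{Linear systems on $X_s$}\label{surfaces}

We call an irreducible curve $G\subset X_s$ a \emph{$(-2)$-curve} if $G^2=-2$ and $G\cdot C=0$. The goal of this section is the following computation.

\begin{theorem}\label{dimension}
Let $x,y\in\ZZ$ and $D=xh+y\beta$.
\begin{enumerate}
\item Let $s\in T_\infty$. Then $e_+$ and $e_-$ are nef on $X_s$, and
$$
h^0(X_s,D)=\begin{cases}1+5x^2-y^2&\textrm{if } |y|\le\sqrt5\,x,\\ 0&\textrm{otherwise.}\end{cases}
$$
\item Let $s\in T_k$. Then $\alpha_k$ is the class of a $(-2)$-curve $R\subset X_s$. If $y\ge\sqrt5\,|x|$, then
$$
h^0(X_s,D)=\begin{cases}1+5(b_kx-a_ky)^2&\textrm{if } a_ky\le b_kx,\\ 0&\textrm{otherwise,}\end{cases}
$$
and every member of $|D|$ contains $R$ with multiplicity at least $\sqrt5\,\epsilon_kx$.
\end{enumerate}
\end{theorem}

The proof rests on three lemmas. They are standard in the theory of anticanonical rational surfaces, see for instance \cite{Har}, and we include their short proofs.

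Let $\mathcal{Q}\subset\Lambda\otimes\RR$ be the closed cone of classes $D$ with $D^2\ge0$ and $D\cdot H\ge0$. The intersection form has signature $(1,10)$, so any two classes of $\mathcal{Q}$ intersect non-negatively.

\begin{lemma}\label{nef lemma}
Let $s\in T$, and let $D\in\mathcal{Q}$ satisfy $D\cdot C=0$. If $D\cdot G\ge0$ for every $(-2)$-curve $G\subset X_s$, then $D$ is nef. Moreover, the class of every $(-2)$-curve lies in $\ker\tau_s$.
\end{lemma}

\begin{proof}
Let $G\ne C$ be an irreducible curve. If $G^2\ge0$, then $G\in\mathcal{Q}$ and $D\cdot G\ge0$.

Assume that $G^2<0$. Adjunction gives $G^2=2p_a(G)-2+G\cdot C$, and $G\cdot C\ge0$. Hence either $G$ is a $(-2)$-curve, or $G^2=-1$ and $G\cdot C=1$. In the latter case $(G+C)^2=0$, so that $G+C\in\mathcal{Q}$ and
$$D\cdot G=D\cdot(G+C)\ge0.$$
This proves the first statement. For the second, a $(-2)$-curve $G$ is disjoint from $C$, so $\OO_C(G)$ is trivial.
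\end{proof}

\begin{lemma}\label{root lemma}
If $s\in T_k$, then $X_s$ contains exactly one $(-2)$-curve $R$, and its class is $\alpha_k$.
\end{lemma}

\begin{proof}
Write $\alpha=\alpha_k$ and $K=K_{X_s}$. As $\OO_C(\alpha)$ is trivial, there is an exact sequence
$$
0\to\OO_{X_s}(K+\alpha)\to\OO_{X_s}(\alpha)\to\OO_C\to0 .
$$
Since $\alpha\cdot H=10a_k>0$, neither $-\alpha$ nor $K-\alpha$ is effective. By Serre duality, $h^2(K+\alpha)=h^2(\alpha)=0$. Therefore $H^1(\alpha)$ surjects onto $H^1(\OO_C)\cong\CC$. Riemann--Roch gives $\chi(\alpha)=0$, so $h^0(\alpha)=h^1(\alpha)\ge1$.

By \eqref{pairing} we have $\alpha\cdot e_+=-2\sqrt5\,\epsilon_k<0$. Thus $e_+$ is not nef, and Lemma \ref{nef lemma} shows that $X_s$ contains a $(-2)$-curve. By Lemmas \ref{nef lemma} and \ref{parameters}, the class of any such curve is $\pm\alpha$, hence it is $\alpha$. The curve is unique because $\alpha^2<0$.
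\end{proof}

\begin{lemma}\label{vanishing lemma}
Let $D\in\Lambda_0$ be nef on $X_s$, with $D^2>0$ and $\tau_s(D)\ne0$. Then $h^0(X_s,D)=1+\frac12D^2$.
\end{lemma}

\begin{proof}
In the exact sequence
$$
0\to\OO_{X_s}(K_{X_s}+D)\to\OO_{X_s}(D)\to\OO_C(D)\to0,
$$
the first term has no higher cohomology, by the Kawamata--Viehweg vanishing theorem for the nef and big divisor $D$ \cite[Theorem 4.3.1]{Laz}. The last term is a non-trivial line bundle of degree zero on an elliptic curve, so it has no cohomology. Hence $h^0(D)=\chi(D)=1+\frac12D^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimension}]
Case (1). Since $\tau_s$ is injective, Lemma \ref{nef lemma} shows that $X_s$ has no $(-2)$-curves, and that all classes of $\mathcal{Q}$ orthogonal to $C$ are nef. In particular $e_+$ and $e_-$ are nef. If $D$ is effective, \eqref{pairing} then gives $|y|\le\sqrt5\,x$.

Conversely, assume that $|y|\le\sqrt5\,x$. The formula is clear for $D=0$. Otherwise the inequality is strict, because $\sqrt5$ is irrational. Then $D\in\mathcal{Q}$ is nef, $D^2=10x^2-2y^2>0$ and $\tau_s(D)\ne0$, so Lemma \ref{vanishing lemma} applies.

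\vskip.3cm

Case (2). The curve $R$ is given by Lemma \ref{root lemma}. As $P_k\in\mathcal{Q}$ and $P_k\cdot R=P_k\cdot C=0$, the class $P_k$ is nef by Lemma \ref{nef lemma}. Following \eqref{basis}, write
$$
D=uP_k+wR,\qquad u=b_kx-a_ky,\quad w=b_ky-5a_kx .
$$
If $u<0$, then $D\cdot P_k=10u<0$ and $|D|$ is empty.

Assume that $u\ge0$. Then $b_kx\ge a_ky\ge0$, and
$$
w\ge\sqrt5\,b_kx-5a_kx=\sqrt5\,\epsilon_kx\ge0 .
$$
For $1\le i\le w$ we have $(uP_k+iR)\cdot R=-2i<0$. Removing one copy of $R$ at a time, we obtain
$$
|D|=|uP_k|+wR .
$$
This proves the statement on multiplicities. It remains to see that $h^0(uP_k)=1+5u^2$. This is clear for $u=0$. For $u>0$ it follows from Lemma \ref{vanishing lemma}, because $uP_k\notin\ZZ\alpha_k=\ker\tau_s$.
\end{proof}

\begin{example}
For $k=1$ we have $(a_1,b_1)=(4,9)$. For the nine points $s\in T_1$, the curve $R$ is the strict transform of a plane curve of degree $40$ with multiplicity $3$ at $p_1$, multiplicity $21$ at $p_2$ and multiplicity $12$ at the other eight points.
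\end{example}

\part{Projective bundles over products of blown-up planes}\label{part 2}

\section{Line bundles on a product of two surfaces}\label{products}

\begin{notation}
Fix a point $s'\in T_\infty$. Write $X':=X_{s'}$ and let $C'\subset X'$ be the strict transform of $\Gamma$. The family $\mathcal{S}:=\mathcal{X}\times X'\to T$ has fibres $S_s=X_s\times X'$. For $x,y\in\ZZ$ consider the line bundle on $\mathcal{S}$
\begin{equation}\label{def M}
M(x,y):=\OO_{\mathcal{X}}(xh+y\beta)\boxtimes\OO_{X'}(yh+5x\beta).
\end{equation}
It depends additively on $(x,y)$. For real $x,y$ we use the same symbol for the corresponding real divisor class.
\end{notation}

\begin{proposition}\label{product formula}
Let $x,y\in\ZZ$.
\begin{enumerate}
\item If $s\in T_\infty$, then $h^0(S_s,M(x,y))=0$ unless $x=y=0$.
\item If $s\in T_k$, then $h^0(S_s,M(x,y))=0$ unless
\begin{equation}\label{thin cone}
\sqrt5\,x\le y\le\frac{b_k}{a_k}\,x .
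\end{equation}
If \eqref{thin cone} holds, then
$$
h^0(S_s,M(x,y))=\big(1+5(b_kx-a_ky)^2\big)\big(1+5(y^2-5x^2)\big).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
By the K\"unneth formula,
$$
h^0(S_s,M(x,y))=h^0(X_s,xh+y\beta)\cdot h^0(X',yh+5x\beta).
$$
By Theorem \ref{dimension} (1), the second factor is non-zero exactly when $y\ge\sqrt5\,|x|$, and then it equals $1+5(y^2-5x^2)$.

If $s\in T_\infty$, the first factor is non-zero only when $|y|\le\sqrt5\,x$. The two inequalities force $y=\sqrt5\,x$, whose only integral solution is $x=y=0$.

If $s\in T_k$, the first factor is computed by Theorem \ref{dimension} (2). We conclude because \eqref{thin cone} is equivalent to the pair of inequalities $y\ge\sqrt5\,|x|$ and $a_ky\le b_kx$: each of the two conditions implies $x\ge0$.
\end{proof}

\begin{remark}
The map $xh+y\beta\mapsto yh+5x\beta$ used in \eqref{def M} multiplies the intersection form by $-5$. It sends $e_+$ to $\sqrt5\,e_+$ and $e_-$ to $-\sqrt5\,e_-$. This is why, for $s\in T_\infty$, the rational plane of the classes $M(x,y)$ meets the pseudoeffective cone of $S_s$ only along the irrational ray spanned by $M(1,\sqrt5)$.

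The positive cone of a single surface does not allow this. If a rational subspace meets it in exactly one ray, that ray spans the radical of the restricted intersection form, and is therefore rational.
\end{remark}

\section{Bigness is not constructible}\label{big section}

We now apply Cutkosky's construction (\cite{Cut}, see also \cite[Section 2.3]{Laz}) to the segment of classes $M(1,t)$, $2\le t\le 3$.

\begin{notation}
Set
$$
\pi:\mathcal{Y}:=\PP\big(M(1,2)\oplus M(1,3)\big)\to\mathcal{S},\qquad L:=\OO_{\mathcal{Y}}(1).
$$
The morphism $\mathcal{Y}\to T$ is smooth and projective, and its fibres $Y_s$ are rational fivefolds.
\end{notation}

\begin{theorem}\label{main}
In the above notation, the following hold.
\begin{enumerate}
\item If $s\in T_\infty$, then $h^0(Y_s,mL_s)=0$ for every $m\ge1$.
\item If $s\in T_k$, then $L_s$ is big and
\begin{equation}\label{volume}
\vol(L_s)=\frac{100\,\epsilon_k^4\,(b_k+4a_k\sqrt5)}{a_k^3}.
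\end{equation}
These numbers decrease strictly to zero as $k\to\infty$.
\item If $s\in T_k$, the least $m\ge1$ for which $|mL_s|$ is non-empty is $m=a_k$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $m\ge1$ we have $\pi_*\OO_{\mathcal{Y}}(m)=\Sym^m(M(1,2)\oplus M(1,3))$, and likewise on each fibre. Hence
\begin{equation}\label{decomposition}
H^0(Y_s,mL_s)=\bigoplus_{j=2m}^{3m}H^0(S_s,M(m,j)).
\end{equation}
Statement (1) follows from Proposition \ref{product formula} (1).

\vskip.3cm

For (2), let $s\in T_k$ and drop the index $k$. By \eqref{bounds}, the interval $[\sqrt5,b/a]$ is contained in $[2,3]$. Therefore \eqref{decomposition} and Proposition \ref{product formula} (2) give
\begin{equation}\label{hilbert}
h^0(Y_s,mL_s)=\sum_{\sqrt5m<j\le bm/a}\big(1+5(bm-aj)^2\big)\big(1+5(j^2-5m^2)\big).
\end{equation}
The term of index $j$ equals $25m^4(b-at)^2(t^2-5)+O(m^2)$, where $t=j/m$. Passing to the limit in the Riemann sums, we find
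$$
\vol(L_s)=5!\cdot25\int_{\sqrt5}^{b/a}(b-at)^2(t^2-5)\,dt .
$$
Set $\delta:=b/a-\sqrt5=\epsilon/a$ and substitute $t=\sqrt5+v$. Then
\begin{align*}
\vol(L_s)&=3000\,a^2\int_0^\delta(\delta-v)^2\,v\,(2\sqrt5+v)\,dv\\
&=3000\,a^2\left(\frac{\sqrt5\,\delta^4}{6}+\frac{\delta^5}{30}\right)\\
&=500\sqrt5\,\frac{\epsilon^4}{a^2}+100\,\frac{\epsilon^5}{a^3}.
\end{align*}
This equals \eqref{volume}, since $5a\sqrt5+\epsilon=b+4a\sqrt5$. The last expression is positive. It decreases strictly to zero, because $\epsilon_k$ does and $a_k$ increases.

\vskip.3cm

For (3), the value $j=b$ occurs in \eqref{hilbert} when $m=a$, so $|aL_s|$ is non-empty. Assume that some $j$ occurs for an integer $m$ with $1\le m<a$. By \eqref{bounds},
$$
0\le bm-aj<m\epsilon<1 .
$$
Thus $bm=aj$. As $a$ and $b$ are coprime, $a$ divides $m$, a contradiction.
\end{proof}

\begin{corollary}\label{answer}
Question \ref{question} has a negative answer in every relative dimension $n\ge5$. More precisely, there is a smooth projective family of rational $n$-folds over the curve $T$, with a line bundle, such that the set of points of $T$ over which the line bundle is big is countable and dense in the classical topology. In particular this set is not constructible.
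\end{corollary}

\begin{proof}
For $n=5$, combine Theorem \ref{main} with Lemma \ref{parameters}. For $n>5$, take $L\boxtimes\OO(1)$ on $\mathcal{Y}\times\PP^{n-5}$. By the K\"unneth formula it is big over the same points as $L$.
\end{proof}

\begin{remark}
By Theorem \ref{main} (3), the first effective multiple of a big line bundle is not bounded in a bounded family. In our family it takes the values $4,72,1292,\dots$.
\end{remark}

\section{Anticanonical divisors}\label{anticanonical section}

In this section we replace the segment of Section \ref{big section} by a square centred at the origin, which corresponds to an anticanonical divisor.

\begin{notation}
Consider the fibre product
$$
\rho:\mathcal{W}:=\PP\big(\OO\oplus M(1,0)\big)\times_{\mathcal{S}}\PP\big(\OO\oplus M(0,1)\big)\to\mathcal{S}.
$$
The morphism $\mathcal{W}\to T$ is smooth and projective, and its fibres $W_s$ are rational sixfolds. Each of the two $\PP^1$-bundles has two disjoint sections, given by the summands. Let $B_s\subset W_s$ be the sum of the inverse images of these four sections and of the two divisors $C\times X'$ and $X_s\times C'$. It is a simple normal crossing divisor, and $K_{W_s}+B_s\sim0$. Set $U_s:=W_s\setminus B_s$.
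\end{notation}

\begin{theorem}\label{anticanonical}
In the above notation, the following hold.
\begin{enumerate}
\item If $s\in T_\infty$, then $h^0(W_s,-mK_{W_s})=1$ for every $m\ge1$.
\item If $s\in T_k$, then $-K_{W_s}$ is big, and $\vol(-K_{W_s})\le18000\,\epsilon_k^2$.
\end{enumerate}
In particular, bigness of the anticanonical divisor is not a constructible condition, and the anticanonical volumes of the $W_s$ do not satisfy the descending chain condition.
\end{theorem}

\begin{proof}
For a line bundle $M$, the relative anticanonical bundle of $\PP(\OO\oplus M)$ is $\OO(2)\otimes M^{-1}$. The direct image of its $m$-th power is $\bigoplus_{|i|\le m}M^{i}$. It follows that
$$
H^0(W_s,-mK_{W_s})=\bigoplus_{|x|,|y|\le m}H^0\big(S_s,M(x,y)\otimes(\OO(mC)\boxtimes\OO(mC'))\big).
$$
If $D\in\Lambda_0$ and $i\ge1$, then $(D+iC)\cdot C=-i<0$. Hence $h^0(X_s,D+mC)=h^0(X_s,D)$, and the same holds on $X'$. By the K\"unneth formula,
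\begin{equation}\label{antiplurigenera}
h^0(W_s,-mK_{W_s})=\sum_{|x|,|y|\le m}h^0(S_s,M(x,y)).
\end{equation}
Statement (1) now follows from Proposition \ref{product formula} (1).

Let $s\in T_k$. The cone \eqref{thin cone} cuts the square $[-1,1]^2$ in the triangle
$$
\Delta_k:=\left\{(x,y)\in\RR^2:\ \sqrt5\,x\le y\le\frac{b_k}{a_k}\,x,\ \ y\le1\right\}\subset[0,1]^2 .
$$
We insert Proposition \ref{product formula} (2) in \eqref{antiplurigenera} and pass to the limit in the Riemann sums. This gives
$$
\vol(-K_{W_s})=6!\cdot25\int_{\Delta_k}(b_kx-a_ky)^2(y^2-5x^2)\,dx\,dy .
$$
The triangle has non-empty interior and the integrand is positive there, so $-K_{W_s}$ is big. On $\Delta_k$ we have $0\le b_kx-a_ky\le\epsilon_kx\le\epsilon_k$ and $0\le y^2-5x^2\le1$, which gives the upper bound.

The last statement follows from Lemma \ref{parameters} and from $\epsilon_k\to0$.
\end{proof}

\begin{corollary}
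If $s\in T_\infty$, every regular function on $U_s$ is constant. If $s\in T_k$, the regular functions on $U_s$ generate its function field.
\end{corollary}

\begin{proof}
The ring of regular functions on $U_s$ is the union of the spaces $H^0(W_s,\OO(mB_s))$, and $B_s\sim-K_{W_s}$. In the first case these spaces have dimension one. In the second case one of them defines a birational map.
\end{proof}

\begin{remark}
None of the $W_s$ is of Fano type. Indeed, normal images of varieties of Fano type under surjective morphisms are of Fano type \cite{FG}, while $W_s$ maps onto $X'$ and $-K_{X'}$ is not big. So Theorem \ref{anticanonical} does not answer \cite[Question 1.1]{CLZ}. It shows that the hypothesis of that question cannot be weakened to bigness of the anticanonical divisor together with the existence of a log canonical Calabi--Yau boundary, even if one only wants the generic anticanonical divisor to be big.
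\end{remark}

\section{Nefness in codimension $c$}\label{nef section}

\begin{notation}
For a $\QQ$-divisor $D$ on a smooth projective variety, let $\BB(D)$ be its stable base locus. The \emph{diminished base locus} of $D$ is
$$
\BB_-(D):=\bigcup_A\BB(D+A),
$$
where $A$ ranges over the ample $\QQ$-divisors. It is empty if and only if $D$ is nef, see \cite{ELMNP}. We say that $D$ is \emph{nef in codimension $c$} if $\BB_-(D)$ contains no subvariety of codimension at most $c$.
\end{notation}

\begin{notation}
For $r\ge1$ set
$$
\pi:\mathcal{Y}^{(r)}:=\PP\big(M(1,2)^{\oplus r}\oplus M(1,3)^{\oplus r}\big)\to\mathcal{S},\qquad L:=\OO_{\mathcal{Y}^{(r)}}(1).
$$
The fibres $Y^{(r)}_s$ over $T$ are smooth rational varieties of dimension $2r+3$. Let $Z_s\subset Y^{(r)}_s$ be the union of the two subbundles $\PP(M(1,2)^{\oplus r})$ and $\PP(M(1,3)^{\oplus r})$. It has codimension $r$.
\end{notation}

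\begin{theorem}\label{codimension}
In the above notation, the following hold.
\begin{enumerate}
\item If $s\in T_\infty$, then $\BB_-(L_s)\subseteq Z_s$.
\item If $s\in T_k$, then $\BB_-(L_s)$ contains the prime divisor $F:=\pi^{-1}(R\times X')$.
\end{enumerate}
In particular, for every $c\ge1$, nefness of line bundles in codimension $c$ is not an open condition in smooth complex projective families, in either the Zariski or the classical topology.
\end{theorem}

\begin{proof}
We use the decomposition
\begin{equation}\label{decomposition r}
\pi_*\OO(m)=\bigoplus_{j=2m}^{3m}\Sym^{3m-j}(\CC^r)\otimes\Sym^{j-2m}(\CC^r)\otimes M(m,j).
\end{equation}

Case (1). Let $A$ be an ample $\QQ$-divisor on $Y^{(r)}_s$. Choose an ample $\QQ$-divisor $G$ on $S_s$ so small that $A-\pi^*G$ is ample. The class $M(1,\sqrt5)$ is the sum of the pull-backs of $e_+$ from $X_s$ and of $\sqrt5\,e_+$ from $X'$, so it is nef by Theorem \ref{dimension} (1). Hence $M(1,t)+G$ is ample for some rational $t\in(2,3)$ close to $\sqrt5$.

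For $m$ sufficiently divisible, $M(m,mt)\otimes\OO(mG)$ is globally generated. Let $(z,z')\in\CC^r\times\CC^r$ be homogeneous coordinates on a fibre of $\pi$, adapted to the splitting. The sections of $m(L_s+\pi^*G)$ that come from the summand $j=mt$ of \eqref{decomposition r} restrict on this fibre to all forms of bidegree $(3m-mt,mt-2m)$. Their common zero locus is $\{z=0\}\cup\{z'=0\}$. Therefore
$$
\BB(L_s+A)\subseteq\BB(L_s+\pi^*G)\subseteq Z_s .
$$

\vskip.3cm

Case (2). For $\sqrt5\le j/m\le9/4$, the multiplicity of $M(m,j)$ in \eqref{decomposition r} is at least a fixed positive constant times $m^{2r-2}$. Comparing with \eqref{hilbert} and using Theorem \ref{main} (2), we see that $h^0(mL_s)$ grows like $m^{2r+3}$. Thus $L_s$ is big, and we can write $L_s\sim_\QQ A+N$ with $\QQ$-divisors $A$ ample and $N$ effective.

Set $\mu:=\sqrt5\,\epsilon_k>0$. By Proposition \ref{product formula} (2) and Theorem \ref{dimension} (2), every section of $M(m,j)$ vanishes along $R\times X'$ to order at least $\mu m$. By \eqref{decomposition r}, every effective $\QQ$-divisor that is $\QQ$-linearly equivalent to $L_s$ then has multiplicity at least $\mu$ along $F$.

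Assume that $F\not\subseteq\BB_-(L_s)$. For every rational $\eta>0$ there is an effective $\QQ$-divisor $D_\eta\sim_\QQ L_s+\eta A$ whose support does not contain $F$. Since $D_\eta+\eta N\sim_\QQ(1+\eta)L_s$, we obtain
$$
\eta\,\mult_FN\ge(1+\eta)\,\mu .
$$
This is false for small $\eta$, and (2) follows.

\vskip.3cm

For the last statement take $r=c+1$. Then $L_s$ is nef in codimension $c$ for $s\in T_\infty$, but not for $s$ in the dense set $\bigcup_kT_k$.
\end{proof}

\subsection{Remaining questions}

Our examples are built from two surfaces and a projective line, so they say nothing about lower dimensions.

\begin{question}
Does Question \ref{question} have an affirmative answer in relative dimension two, three or four?
\end{question}

The line bundle of Theorem \ref{codimension} is not nef on the very general fibre, because $M(1,2)$ and $M(1,3)$ are not. Openness of nefness for line bundles in characteristic zero therefore remains an open problem.

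\end{document}
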